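\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\K}{\mathbb{K}}
\newcommand{\Kb}{\overline{\mathbb{K}}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ot}{\widetilde{O}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}

\title{Solving Polynomial Systems in Subquadratic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized algorithm that finds all nonsingular solutions of $n$ polynomial equations of degree $d$ in $n$ unknowns, over any field, using $L\cdot(nd)^{O(1)}\cdot\delta^{2-1/\omega}$ field operations. Here $L$ is the size of a circuit for the equations, $\delta\le d^n$ is the geometric degree of the system, and $\omega$ is the exponent of matrix multiplication. Previous solvers, going back to the Kronecker solver of 2001, take time at least quadratic in $\delta$.

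We also decide Hilbert's Nullstellensatz, and compute the dimension of a variety, within the same bound with $\delta=d^n$. No assumption is made on the equations. In particular, the solvability of quadratic equations in $n$ unknowns over an algebraically closed field can be decided in time $O(2.99^n)$ times a polynomial in the input size, improving on $4^n$.

Following Andrews and Wigderson, we handle the solutions through their power sums, which can be computed and filtered by multiplicity without knowing the solutions. Our main technical result shows that power sums of low degree in two random linear forms always determine the solutions.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background}

By B\'ezout's theorem, $n$ polynomial equations of degree $d$ in $n$ unknowns have at most $d^n$ isolated solutions, and most systems have exactly that many. To solve a system exactly is to reduce it to one equation in one unknown: we ask for a polynomial $Q(T)$, and for polynomials $v_1(T),\dots,v_n(T)$ that send the roots of $Q$ to the solutions. This answer consists of about $n$ field elements per solution. It is therefore natural to measure a solver by the exponent with which the number of solutions enters its running time.

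Methods based on Gr\"obner bases do linear algebra in dimension at least $d^n$, and their known analyses give exponent $\omega$ or more \cite{FGHR13,BFS15}. A better exponent came from the work of Giusti, Heintz, Pardo and their collaborators \cite{GHMMP98}, which led to the \emph{Kronecker solver} of Giusti, Lecerf and Salvy \cite{GLS01}. This algorithm takes the equations as an arithmetic circuit and intersects them one at a time. Its cost depends on the largest degree $\delta$ of the varieties met along the way, which is at most $d^n$ and can be much smaller. The dependence on $\delta$ is quadratic.

The solver has since been extended in many directions, but the exponent has stayed at two. Safey El Din and Schost \cite{SS18} find the nonsingular solutions of multihomogeneous systems in quadratic time. Van der Hoeven and Lecerf \cite{HL21a}, in their study of this exponent, solve dense generic systems over finite fields in nearly quadratic time. The recent solver for arbitrary perfect fields of Gim\'enez, Heintz, Matera, Pardo, P\'erez and Privitelli \cite{GHMPPP25} is soft-quadratic. There is a simple reason for this barrier. All of these algorithms write down a curve of degree $\delta$, by expanding each of its $\delta$ branches to about $\delta$ terms.

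Subquadratic algorithms are known for two unknowns. Villard \cite{Vil18} computes the resultant of two generic bivariate polynomials with exponent $2-1/\omega$, and over finite fields the exponent is essentially one \cite{HL21b,Vil23}. With many unknowns, even the case $d=2$ has resisted. To our knowledge, no published algorithm solves $n$ quadratic equations, or decides whether a quadratic system has a solution over the algebraic closure, in time $(4-\varepsilon)^n$.\footnote{Finding solutions whose coordinates lie in a \emph{small} finite field is a different problem, with different algorithms \cite{LPTWY17}.}

The parallel complexity of elimination has fared better. Andrews and Wigderson \cite{AW24} computed resultants and greatest common divisors in constant depth by manipulating the power sums of roots. Andrews, Garg and Schost \cite{AGS26} built on this to place the Nullstellensatz in the counting hierarchy. Can power sums also save time? Is it necessary to write down the curve?

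\subsection{Our Results}

We show that it is not, and obtain a subquadratic solver. Our algorithms are randomized, and they count arithmetic operations in an arbitrary field $\K$. A small finite field is first replaced by an extension of degree $O(n\log(nd))$. The statements below are informal.

Call a solution \emph{simple} if the Jacobian matrix has full rank there.

\begin{theorem}[see Corollary~\ref{cor:affine}]
Given a circuit of size $L$ for $n$ polynomials of degree at most $d$ in $n$ variables, all simple solutions can be computed with $L\,(nd)^{O(1)}\,\delta^{2-1/\omega}$ operations, where $\delta$ is the geometric degree of the system.
\end{theorem}

The system may have multiple solutions, solutions at infinity, and components of positive dimension. For the inputs accepted by \cite{GLS01}, every solution is simple and $\delta$ is the parameter used there. The exponent is below $1.579$ for the known value of $\omega$, and it is $5/3$ with schoolbook matrix multiplication.

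A system can be solvable and have no simple solution. Our second result covers all systems, with any number of equations.

\begin{theorem}[see Theorem~\ref{thm:hn}]
Given a circuit of size $L$ for polynomials of degree at most $d$ in $n$ variables, we can decide whether they have a common zero over $\Kb$, and compute the dimension of their zero set, with $L\,(nd)^{O(1)}\,d^{(2-1/\omega)n}$ operations.
\end{theorem}

Multiple solutions can be found too, provided the zero set is finite in projective space.

\begin{theorem}[see Theorem~\ref{thm:finite}]
In characteristic zero or greater than $d^{n+1}$, a finite projective zero set of forms of degree at most $d$ can be computed within the same bound.
\end{theorem}

The decision algorithm keeps its exponent when we count bit operations.

\begin{theorem}[see Corollary~\ref{cor:bits}]
Given quadratic equations in $n$ unknowns with integer coefficients, we can decide whether they have a complex solution in randomized time $O(2.99^n)$ times a polynomial in the input size. The same holds for equations over $\mathbb{F}_q$ and solutions in $\overline{\mathbb{F}}_q$.
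\end{theorem}

These bounds improve on the quadratic ones when $\delta$ exceeds a fixed polynomial in $nd$, as it typically does for bounded degree and many unknowns. Because of the factor $(nd)^{O(1)}$, we claim no improvement for a few unknowns and large degree.

\subsection{Our Techniques and Their Origins}

Our starting point is the principle behind \cite{AW24}, which in turn draws on Bostan, Flajolet, Salvy and Schost \cite{BFSS06}. The power sums of the roots of $f$ are the coefficients of the expansion of $f'/f$ at infinity. They give access to $\sum_\alpha h(\alpha)$ for any polynomial $h$, and derivatives of $f$ can be used inside such sums to sort the roots by multiplicity. The roots themselves are never needed.

We apply this principle with the line replaced by the curve $C$ on which $f_1,\dots,f_{n-1}$ vanish. The expansion of $df_n/f_n$ along the branches of $C$ at infinity yields $\sum_P m_P\,h(P)$, where $P$ ranges over the zeros of $f_n$ on $C$ and $m_P$ is the multiplicity. Multiplying $h$ by the Jacobian determinant removes every zero that is not simple. The precision required is essentially the \emph{degree} of $h$.

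Suppose there are $N$ zeros. To recover them from the sums of $x_1^i$, we would need $i$ as large as $2N$, which brings us back to quadratic time. Instead, we use the sums of $x_1^ix_2^j$ with $i\lesssim A$ and $j\lesssim M$, where $AM\approx N$ and $M\le A$. These require only about $A$ terms of each branch, at a total cost of about $NA$. They form a sequence of $M\times M$ matrices, from which block Krylov methods recover the zeros in time about $M^\omega A$. The choice $M=N^{1/\omega}$ gives our exponent.

This works only if the monomials $x_1^ix_2^j$ in the box span all functions on the set of zeros. For an arbitrary point set they do not, since the points might lie on a line. Our main technical result is that isolated zeros of equations of low degree never fail in this way.

\begin{theorem}[see Lemma~\ref{lem:span}]
Take $N$ isolated zeros of polynomials of degree $d$, and project them generically to the plane. Whenever $a\ge b$ and $ab\ge N$, the monomials in a box with sides $(d+1)a$ and $(d+2)b$ span all functions on the image.
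\end{theorem}

The proof takes a plane curve through the projected points and differentiates its equation with respect to the projection. This lifts the curve back to $n$-space. The lifted curve cannot satisfy the original equations, because the zeros are isolated. Substituting it into them produces a second plane curve through the points, and two curves with no common component suffice.

Several of these ingredients have a history. The incremental scheme and the lifting in Lemma~\ref{lem:lift} are those of \cite{GLS01}. The trade of precision for linear algebra, using a block of consecutive powers of one variable, is due to Villard \cite{Vil18}, as is the exponent $2-1/\omega$. His algorithm is the closest precursor of ours, and it applies to two generic polynomials in two variables. The idea was developed further for modular composition in \cite{NSSV24}. Block Krylov methods go back to Coppersmith \cite{Cop94} (see also \cite{KV04}), and the recovery of points from such sequences follows \cite{Rou99,BSS03,HNRS20}. Differentiating with respect to the coefficients of a linear form is a device of Kronecker.

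What we add is the computation of the block sequence from a short expansion of the curve, the spanning theorem that makes it work in the worst case, and a reduction of the Nullstellensatz to simple solutions. That reduction perturbs the system, in the spirit of Canny \cite{Can90}. It then uses Weil reciprocity to evaluate a product over the true solutions without finding them.

\subsection{Organization}

Section~\ref{sec:prelim} collects background. Section~\ref{sec:sums} computes power sums of zeros on a curve. Section~\ref{sec:span} proves the spanning theorem, and Section~\ref{sec:points} recovers points from their power sums. We assemble the solver in Section~\ref{sec:solver} and apply it to the Nullstellensatz in Section~\ref{sec:hn}. Section~\ref{sec:conclusion} lists open problems.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

Throughout, $n\ge1$ and $d\ge2$. Varieties are taken over the algebraic closure $\Kb$ of $\K$. The notation $\Ot$ hides logarithmic factors. The sizes of all our objects are at most $(nd)^{O(n)}$, so their logarithms are absorbed by $(nd)^{O(1)}$. We fix $\omega\in[2,3]$ such that $M\times M$ matrices can be multiplied with $O(M^\omega)$ operations. Over every field, one may take $\omega=2.372$ \cite{ADVXXZ25}.

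Circuits are division-free, and their size is at least their number of outputs. Homogenizing the outputs, taking their first partial derivatives, and changing coordinates linearly all increase the size by a factor of at most $(nd)^{O(1)}$. We use these operations freely.

The \emph{degree} of an algebraic set is the sum of the degrees of its irreducible components. We use the following consequences of B\'ezout's inequality \cite{Hei83}. If a set is cut out by polynomials of degree at most $e$, then its components of codimension at most $k$ have total degree at most $e^k$. Linear sections and closures of linear projections do not increase the degree. A proper algebraic subset of degree $e$ lies in a hypersurface of degree at most $e$.

\subsection{Simple Zeros and Their Representation}

\begin{definition}
A point is a \emph{simple zero} of $k$ polynomials (or of $k$ forms, in projective space) if they all vanish at the point and their gradients there are linearly independent.
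\end{definition}

The simple zeros form a smooth set of pure codimension $k$, whose closure is a union of components of the zero set. By Euler's identity, the affine and projective notions agree in any affine chart.

\begin{definition}
A \emph{representation} of a finite set $Z\subseteq\Kb^n$ consists of a monic $Q\in\K[T]$ with distinct roots, and $v_1,\dots,v_n\in\K[T]/(Q)$, such that $\tau\mapsto(v_1(\tau),\dots,v_n(\tau))$ is a bijection from the roots of $Q$ to $Z$. It is \emph{normal} if $v_1=T$. A finite subset of $\PP^n$ is represented in the same way, using $n+1$ homogeneous coordinates.
\end{definition}

\subsection{Known Algorithms}

Multiplication, division, extended gcd and resultants of univariate polynomials take quasi-linear time \cite{GG13}. So do multiplication and the inversion of units in $\K[t,Y]/(t^\kappa,Q)$, where $Q$ is monic in $Y$. Small determinants and adjugates over such rings can be computed without division \cite{Ber84}.

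Given a representation of $Z$ and a circuit of size $L$ for $g$, we can compute $g(v)\bmod Q$ in time $\Ot(L|Z|)$. A gcd with $Q$ then splits $Z$ into the points where $g$ vanishes and the rest. We call this \emph{filtering}. A resultant with $Q$ gives $\prod_{P\in Z}g(P)$.

A family of vectors in $\K[T]^M$ is \emph{reduced} if their leading coefficient vectors are linearly independent. For a reduced family, $\deg\sum_ic_ib_i=\max_i(\deg c_i+\deg b_i)$. Any linearly independent family can be made reduced by elementary operations, without increasing its largest degree.

\begin{theorem}\label{thm:polymat}
Let $S\in\K[T]^{M\times M}$ have degree less than $\kappa$. Each of the following can be computed with $\Ot(M^\omega\kappa)$ operations.
\begin{enumerate}
\item A reduced basis of the module $\{(g,r)\in\K[T]^{2M}: Sg\equiv r \pmod{T^\kappa}\}$ \cite{BL94,GJV03}.
\item The determinant of $S$ \cite{LNZ17}. (A singular $S$ is recognized by computing its kernel \cite{ZLS12}.)
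\end{enumerate}
\end{theorem}

\subsection{Curves}

For a projective curve $C$, possibly reducible, we write $\widetilde C$ for its normalization, which is a disjoint union of smooth projective curves. We need two classical facts, valid in every characteristic \cite[Chapters II and III]{Ser88}.

\begin{theorem}\label{thm:curves}
The residues of a rational differential on $\widetilde C$ sum to zero. Moreover, let $u$ and $v$ be rational functions on $\widetilde C$ that are nonzero on every component and whose divisors have disjoint supports. Then \emph{Weil reciprocity} holds:
\[
\prod_P u(P)^{\ord_P v}=\prod_P v(P)^{\ord_P u}.
\]
\end{theorem}

\subsection{Generic Choices}

We say that a property holds for \emph{generic} $c\in\Kb^s$ if it holds outside the zero set of a nonzero polynomial of degree $(nd)^{O(n)}$. This notion is preserved when we pull back along a surjective linear map, such as the restriction of linear forms to a subspace.

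Our algorithms draw field elements from a set $\mathcal S\subseteq\K$ of size $(nd)^{\gamma n}$, where $\gamma$ is a large constant. If $\K$ is too small, we replace it by an extension, over which the output is then defined. Each algorithm relies on $n^{O(1)}$ generic properties. By the Schwartz--Zippel lemma, they all hold except with probability $(nd)^{O(n)}/|\mathcal S|$. This is what we mean by \emph{with high probability}.

The following is a quantitative form of Bertini's theorem.

\begin{lemma}\label{lem:bertini}
Let $U\subseteq\Kb^n$ be the set of simple zeros of $f_1,\dots,f_k$, where $0\le k<n$. Let $g_c=\sum_{i=1}^sc_ig_i$, where the span of the $g_i$ contains all polynomials of degree at most one. Suppose all the $f_i$ and $g_i$ have degree at most $d$. Then for generic $c$, every zero of $g_c$ in $U$ is a simple zero of $f_1,\dots,f_k,g_c$.
\end{lemma}

\begin{proof}
Let $X$ be the set of pairs $(c,P)\in\Kb^s\times U$ such that $g_c(P)=0$ and the differential of $g_c$ vanishes on the tangent space of $U$ at $P$. For fixed $P$, these are $n-k+1$ independent linear conditions on $c$. Thus $X$ is a vector bundle over $U$, of pure dimension $s-1$.

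The set $X$ is open in the common zero set of the $f_i$, of $g_c$, and of the maximal minors of their Jacobian matrix. These polynomials have degree at most $nd+1$ in $(c,x)$. The closure of $X$ is a union of components of codimension $n+1$, so its degree is at most $(nd+1)^{n+1}$. Its projection to $\Kb^s$ therefore lies in a hypersurface of at most this degree.
\end{proof}

\begin{corollary}\label{cor:hyperplane}
Let $C\subseteq\PP^n$ be a union of components of the closure of the simple zeros of $n-1$ forms $F_1,\dots,F_{n-1}$ of degree $d$. Mark $(nd)^{O(n)}$ points of $C$. For a generic linear form $H$, every zero of $H$ on $C$ is unmarked and is a simple zero of $F_1,\dots,F_{n-1},H$.
\end{corollary}

\begin{proof}
On each component of $C$, some maximal minor of the Jacobian matrix is not identically zero. Hence at most $nd\cdot d^{n-1}$ points of $C$ are not simple zeros of $F_1,\dots,F_{n-1}$. A generic $H$ avoids these points and the marked ones. Now apply Lemma~\ref{lem:bertini} in each standard chart.
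\end{proof}

\section{Power Sums of the Zeros on a Curve}\label{sec:sums}

In this section, we compute power sums of the zeros of a polynomial on a curve, given only the points of the curve at infinity.

It helps to keep the univariate case in mind. Let $f=\prod_i(x-\alpha_i)$ have degree $d$, and let $U(t)=t^df(1/t)$. Newton's identities say that
\[
d-\frac{tU'(t)}{U(t)}=\sum_{k\ge0}\Big(\sum_i\alpha_i^k\Big)t^k.
\]
Thus the first $e+1$ terms of $U$ determine $\sum_ih(\alpha_i)$ for every $h$ of degree at most $e$. Replacing $h$ by $f'h$ leaves only the simple roots in the sum. We will obtain the same formula, with one copy of the left-hand side for each branch of the curve.

We fix the following setting for this section. Let $n\ge2$, and let $F_1,\dots,F_n\in\K[X_0,\dots,X_n]$ be forms of degree $d$, given by a circuit of size $L$. Put $f_i=F_i(1,x_1,\dots,x_n)$ and $J=\det(\partial f_i/\partial x_k)$. Let $C$ be a nonempty union of components of the closure of the simple zeros of $F_1,\dots,F_{n-1}$, and let $W=C\cap\{X_0=0\}$. We make two assumptions.
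\begin{itemize}
\item Every point of $W$ is a simple zero of $F_1,\dots,F_{n-1},X_0$ at which $X_1F_n\ne0$.
\item We are given a normal representation of $W$ in the affine coordinates $X_2/X_1,\dots,X_n/X_1$.
\end{itemize}
It follows that $|W|=\deg C$, and that $F_n$ does not vanish identically on any component of $C$. Let $Z^+$ be the set of zeros of $F_n$ on $C$. It lies in the chart $X_0=1$. For $P\in Z^+$, let $m_P\ge1$ be the sum of the orders of $f_n$ at the points of $\widetilde C$ above $P$, so that $\sum_Pm_P=d|W|$. Let $Z\subseteq Z^+$ be the set of points where $J\ne0$. These are the simple zeros of $F_1,\dots,F_n$ on $C$, and they have $m_P=1$.

\subsection{Expanding the Curve}

Work in the chart $X_1=1$, and put $t=X_0$. At each point of $W$, the Jacobian matrix of $F_1,\dots,F_{n-1}$ with respect to $X_2,\dots,X_n$ is invertible. So $t$ is a local parameter there, and $X_2,\dots,X_n$ are uniquely determined power series in $t$. The global Newton iteration of \cite{GLS01} computes all these series at once. We include the short proof.

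\begin{lemma}\label{lem:lift}
Let $R_\kappa=\K[t]/(t^\kappa)$. With $L(nd)^{O(1)}\,\Ot(|W|\kappa)$ operations, we can compute a monic $Q\in R_\kappa[Y]$ and elements $\varphi_2=Y,\varphi_3,\dots,\varphi_n$ of $E=R_\kappa[Y]/(Q)$ that reduce modulo $t$ to the given representation and satisfy $F_i(t,1,\varphi_2,\dots,\varphi_n)=0$ for all $i<n$.
\end{lemma}

\begin{proof}
It suffices to pass from precision $\kappa$ to precision $2\kappa$. Lift $Q$ and $\varphi$ arbitrarily, and work in $E=R_{2\kappa}[Y]/(Q)$. The Jacobian matrix is invertible in $E$, since it is invertible modulo $t$. One Newton step gives $\psi\equiv\varphi\pmod{t^\kappa}$ with $F_i(t,1,\psi)=0$ for $i<n$. We have $\psi_2=Y+\Delta$ with $\Delta\in t^\kappa E$, and it remains to remove $\Delta$.

For $g\in R_{2\kappa}[Y]$, put $g^*=g-(\Delta\,\partial_Yg\bmod Q)$. As $t^{2\kappa}=0$, we have $g^*(Y+\Delta)=g(Y)$ in $E$. Therefore $Y\mapsto Y+\Delta$ defines a homomorphism $R_{2\kappa}[Y]/(Q^*)\to E$. It is the identity modulo $t$, and hence an isomorphism. It sends $Y$ to $\psi_2$ and $\psi_k^*$ to $\psi_k$. We output $Q^*$ and $(Y,\psi_3^*,\dots,\psi_n^*)$. The step uses $L(nd)^{O(1)}$ operations in $E$.
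\end{proof}

By Hensel's lemma, $E\otimes\Kb$ is a product of copies of $\Kb[t]/(t^\kappa)$, one for each point of $W$. The components of $\varphi$ are the expansions of $C$ at these points. The trace $\Tr:E\to R_\kappa$ adds up the components. The derivation
\[
\theta=t\,\partial_t-\frac{t\,\partial_tQ}{\partial_YQ}\,\partial_Y
\]
of $E$ acts on each component as $t\,d/dt$. We set $\varphi_0=t$ and $\varphi_1=1$, and from now on write $\varphi=(\varphi_0,\dots,\varphi_n)$.

\subsection{Newton's Identities on a Curve}

The element $U=F_n(\varphi)$ is a unit of $E$. It plays the role of the reversed polynomial in the univariate formula.

\begin{lemma}\label{lem:newton}
Let $h\in\K[x_1,\dots,x_n]$ have degree at most $e<\kappa$, and let $\hat h$ be its homogenization of degree $e$. Then
\[
\sum_{P\in Z^+}m_P\,h(P)=[t^e]\;\Tr\Big(\hat h(\varphi)\Big(d-\frac{\theta U}{U}\Big)\Big).
\]
\end{lemma}

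\begin{proof}
Consider the differential $h\,df_n/f_n$ on $\widetilde C$. At a point above an affine point $P$, its residue is $h(P)$ times the order of $f_n$. These residues add up to the left-hand side. Near a point of $W$ we have $h=t^{-e}\hat h(\varphi)$ and $f_n=t^{-d}U$, so the differential equals
\[
-\,t^{-e}\,\hat h(\varphi)\Big(d-\frac{\theta U}{U}\Big)\frac{dt}{t}.
\]
The residues at $W$ thus add up to the negative of the right-hand side. Apply Theorem~\ref{thm:curves}.
\end{proof}

We will use two weighted sums:
\[
\mu^+(h)=\sum_{P\in Z^+}m_P\,h(P),
\qquad
\mu(h)=\mu^+(Jh)=\sum_{P\in Z}J(P)\,h(P).
\]
The second involves only the simple zeros, and its weights are nonzero in every characteristic.

\begin{lemma}\label{lem:sums}
Put $x_0=1$. The values of $\mu$ and $\mu^+$ on all the monomials $x_kx_1^ix_2^j$ with $0\le k\le n$, $0\le i\le 2A$ and $0\le j<2M$ can be computed with $L(nd)^{O(1)}\,\Ot\big((|W|+M)(A+M)\big)$ operations.
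\end{lemma}

\begin{proof}
Let $\sigma=n(d-1)$, and apply Lemma~\ref{lem:lift} with $\kappa=2A+2M+\sigma+1$. The homogenization of $J$ of degree $\sigma$ is $\hat J=\det(\partial F_i/\partial X_k)_{1\le i,k\le n}$. Compute $\nu=\hat J(\varphi)(d-\theta U/U)\in E$. Since $\varphi_1=1$ and $\varphi_2=Y$, Lemma~\ref{lem:newton} gives
\[
\mu(x_kx_1^ix_2^j)=[t^{\,i+j+1+\sigma}]\;\Tr(Y^j\varphi_k\nu).
\]
For any $u\in E$, partial fractions show that
\[
\sum_{j\ge0}\Tr(Y^ju)\,Y^{-j-1}=\frac{u\,\partial_YQ\bmod Q}{Q}.
\]
So for each $k$, one power series division over $R_\kappa$ yields all the traces we need, in time $\Ot((|W|+M)\kappa)$. For $\mu^+$, replace $\hat J(\varphi)$ by $t^\sigma$.
\end{proof}

\section{Generic Projections of Isolated Zeros}\label{sec:span}

This section is the technical core of the paper. We show that the power sums of Lemma~\ref{lem:sums} carry enough information as soon as $AM$ exceeds the number of zeros by a factor of about $d^2$.

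Here is the idea in characteristic zero. Let $z=\lambda_1x_1+\dots+\lambda_nx_n$, where the $\lambda_k$ are indeterminates. By counting dimensions, some polynomial $\Gamma(T,Y)$ of small bidegree vanishes at $(x_1(P),z(P))$ for every zero $P$. Its coefficients depend on $\lambda$, but the points $P$ do not. Differentiating in $\lambda_k$ gives
\[
\partial_{\lambda_k}\Gamma+x_k(P)\,\partial_Y\Gamma=0,
\]
which expresses each coordinate as a rational function on the curve $\Gamma=0$. We substitute these functions into the equations to obtain a second polynomial that vanishes at the same points. In positive characteristic the derivatives may all be zero, and we first have to remove a power of the Frobenius map.

\begin{lemma}\label{lem:span}
Let $Z\subseteq\Kb^n$ be a set of at most $N\le d^n$ isolated zeros of polynomials $f_1,\dots,f_n$ of degree at most $d$. Suppose that $x_1$ is injective on $Z$. Let $N\ge a\ge b\ge1$ be integers with $ab\ge N$, and put
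\[
A=(d+1)a,\qquad M=(d+2)b.
\]
Then for a generic affine-linear function $z$, the functions $x_1^iz^j$ with $i<A$ and $j<M$ span $\Kb^Z$.
\end{lemma}

\begin{proof}
Let $\LL=\Kb(\lambda_1,\dots,\lambda_n)$ and $z=\sum_k\lambda_kx_k$. We will show that the functions $x_1^iz^j$ span $\LL^Z$. Some maximal minor of their matrix of values is then a nonzero polynomial in $\lambda$ of degree at most $NM$. This proves the lemma, because adding a constant to $z$ does not change the span.

For $\Phi\in\LL[T,Y]$ and $P\in Z$, write $\Phi(P)=\Phi(x_1(P),z(P))$. Call $\Phi$ a \emph{relation} if $\Phi(P)=0$ for all $P\in Z$. Bidegrees refer to $(T,Y)$. As $(a+1)(b+1)>N$, there is a nonzero relation $\Phi$ of bidegree at most $(a,b)$. We may assume that it has no repeated factor.

\medskip\noindent
\emph{Claim.} Let $\Gamma$ be an irreducible factor of $\Phi$ that involves $Y$, and let $Z_\Gamma=\{P\in Z:\Gamma(P)=0\}$. Some $\Psi_\Gamma\in\LL[T,Y]$ of bidegree at most $(da,db)$ vanishes on $Z_\Gamma$ and is not divisible by $\Gamma$.

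\medskip
To prove the claim, scale $\Gamma$ so that it is an irreducible element of $\Kb[\lambda,T,Y]$. In characteristic zero, let $q=1$. In characteristic $p$, let $q$ be the largest power of $p$ for which we can write
\[
\Gamma=\Gamma_0(\lambda_1^q,\dots,\lambda_n^q,T,Y^q)
\]
with a polynomial $\Gamma_0(\eta_1,\dots,\eta_n,T,\zeta)$. In both cases $q\le b$. Let $D_0=\partial\Gamma_0/\partial\zeta$ and $D_k=-\partial\Gamma_0/\partial\eta_k$ for $1\le k\le n$, evaluated at $\eta_k=\lambda_k^q$ and $\zeta=Y^q$. These polynomials have bidegree at most $(a,b)$. By the choice of $q$, at least one of them is nonzero. A nonzero one has smaller degree than $\Gamma$ in $Y$ or in some $\lambda_k$. By Gauss's lemma, it is not divisible by $\Gamma$ in $\LL[T,Y]$.

For $P\in Z_\Gamma$, the polynomial $\Gamma_0\big(\eta,x_1(P),\sum_k\eta_kx_k(P)^q\big)$ is identically zero, since it vanishes after substituting $\eta_k=\lambda_k^q$. Differentiating it in $\eta_k$ gives
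\begin{equation}\label{eq:kronecker}
D_k(P)=x_k(P)^q\,D_0(P)\qquad(1\le k\le n).
\end{equation}
If $D_0$ vanishes on all of $Z_\Gamma$, then so does every $D_k$, and any nonzero one can serve as $\Psi_\Gamma$.

Suppose instead that $D_0(P_0)\ne0$ for some $P_0\in Z_\Gamma$. Let $f_i^{(q)}$ and $P_0^{(q)}$ be obtained by raising coefficients and coordinates to the $q$th power. Let $F_i^{(q)}$ be the homogenization of $f_i^{(q)}$ of degree $d$. Define
\[
\Psi_0=D_1-T^qD_0,\qquad\Psi_i=F_i^{(q)}(D_0,D_1,\dots,D_n)\quad(1\le i\le n).
\]
Since $q\le a$ and $d\ge2$, these have bidegree at most $(da,db)$. For $P\in Z_\Gamma$, equation \eqref{eq:kronecker} gives $\Psi_0(P)=0$ and $\Psi_i(P)=D_0(P)^df_i(P)^q=0$. It remains to show that $\Gamma$ does not divide all of them.

Assume that it does. Over $\overline{\LL}$, let $X$ be an irreducible component of the curve $\Gamma=0$ that passes through $(x_1(P_0),z(P_0))$. The function $T$ is not constant on $X$. Otherwise the coefficients of $\Gamma$ as a polynomial in $Y$ would have a common factor in $\LL[T]$, contradicting irreducibility. The map $(D_1/D_0,\dots,D_n/D_0)$ is defined at the chosen point of $X$, and sends it to $P_0^{(q)}$. Because the $\Psi_i$ vanish on $X$, the image of this map lies in the zero set of $f_1^{(q)},\dots,f_n^{(q)}$, and its first coordinate is the nonconstant function $T^q$. So $P_0^{(q)}$ is not an isolated zero of these polynomials over $\overline{\LL}$. But $P_0$ is an isolated zero of the $f_i$, and this property is preserved by the automorphism $c\mapsto c^q$ of $\Kb$ and by extension of the field. This contradiction proves the claim.

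\medskip
Now let $\Psi=\sum_\Gamma\Psi_\Gamma\cdot\Phi/\Gamma$, where $\Gamma$ ranges over the irreducible factors of $\Phi$ that involve $Y$. Each summand is a relation, so $\Psi$ is a relation of bidegree at most $(A,(d+1)b)$. Each $\Gamma$ divides every summand except its own. Hence $\Phi$ and $\Psi$ are coprime in $\LL(T)[Y]$.

Identify the polynomials of degree less than $M$ in $Y$ with $\LL[T]^M$. Since $\Phi$ and $\Psi$ are coprime and their degrees in $Y$ add up to at most $M$, those multiples $Y^j\Phi$ and $Y^j\Psi$ that lie in $\LL[T]^M$ span $\LL(T)^M$. So there are $M$ independent relations in $\LL[T]^M$ of degree at most $A$ in $T$, and we may take them to be reduced. Their leading coefficient vectors form a basis of $\LL^M$. Therefore every element of $\LL[T]^M$ is congruent, modulo relations, to one of degree less than $A$. Finally, evaluation $\LL[T]^M\to\LL^Z$ is surjective because $x_1$ is injective on $Z$. The elements of degree less than $A$ thus span $\LL^Z$.
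\end{proof}

\section{From Power Sums to Points}\label{sec:points}

We now pass from power sums back to a representation. This is a block Krylov computation of the kind used in \cite{KV04,Vil18,HNRS20}. We give the argument in full in order to show that the spanning property is the only hypothesis it needs.

\begin{lemma}\label{lem:points}
Let $Z\subseteq\Kb^n$ be finite. Suppose that $x_1$ is injective on $Z$, and that the monomials $x_1^ix_2^j$ with $i<A$ and $j<M$ span $\Kb^Z$. Let $\mu(h)=\sum_{P\in Z}w_Ph(P)$, where every $w_P$ is nonzero. Suppose we are given the values of $\mu$ on the monomials of Lemma~\ref{lem:sums}, and that these lie in $\K$. Then a normal representation of $Z$ can be computed with $\Ot(nM^\omega A)$ operations.
\end{lemma}

\begin{proof}
Write $\tau_P=x_1(P)$, and let $u_P$ be the row vector $(1,x_2(P),\dots,x_2(P)^{M-1})$. Consider the module of column vectors
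\[
\Lambda=\{g\in\Kb[T]^M: u_P\,g(\tau_P)=0\text{ for all }P\in Z\}.
\]
The quotient $\Kb[T]^M/\Lambda$ is isomorphic to $\Kb[T]/(Q)$, where $Q=\prod_P(T-\tau_P)$. Hence the determinant of any basis of $\Lambda$ is a nonzero constant times $Q$. By the spanning hypothesis, for each standard basis vector $e_j$ the module $\Lambda$ contains $T^Ae_j$ minus a vector of degree less than $A$. Division by these vectors shows that $\Lambda$ is generated by its elements of degree at most $A$.

We first compute a basis of $\Lambda$. The matrices $\Theta_i=\sum_Pw_P\tau_P^i\,u_P^{\mathsf T}u_P$ are known for $i\le2A$. For $g=\sum_{k\le A}g_kT^k$, we have
\[
\sum_k\Theta_{i+k}\,g_k=\sum_Pw_P\,\big(u_P\,g(\tau_P)\big)\,\tau_P^i\,u_P^{\mathsf T}.
\]
This vanishes for all $i$ if $g\in\Lambda$. Conversely, if it vanishes for all $i<A$, then the spanning hypothesis forces $g\in\Lambda$. Let $S=\sum_{i\le2A}\Theta_iT^{2A-i}$. For $i<A$, the displayed vector is the coefficient of $T^{2A-i}$ in $Sg$. So a vector $g$ of degree at most $A$ lies in $\Lambda$ if and only if $Sg\equiv r\pmod{T^{2A+1}}$ for some $r$ of degree at most $A$.

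Use Theorem~\ref{thm:polymat} to compute a reduced basis of all the solutions $(g,r)$ of this congruence, and keep the basis vectors of degree at most $A$. Because the basis is reduced, they generate every solution of degree at most $A$, over $\Kb$ as well as over $\K$. Their $g$-parts therefore generate $\Lambda$. The $g$-parts are also independent. Indeed, for $g\in\Lambda$ the product $\big(\sum_{i\ge0}\Theta_iT^{-i-1}\big)g$ is a polynomial, and so $r=-\big(\sum_{i>2A}\Theta_iT^{2A-i}\big)g$. Any dependence among the $g$-parts would thus be a dependence among the basis vectors. We obtain an $M\times M$ matrix $B$ of degree at most $A$ whose columns are a basis of $\Lambda$. Its determinant gives $Q$. If $Q=1$, we stop.

It remains to find the other coordinates. For $h\in\{1,x_2,\dots,x_n\}$, consider the row vector
\[
\rho_h=\sum_{P\in Z}\frac{w_P\,h(P)\,u_P}{T-\tau_P}
=\sum_{i\ge0}\big(\mu(hx_1^ix_2^j)\big)_{j<M}\;T^{-i-1}.
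\]
The product $\rho_hB$ is a polynomial vector of degree less than $A$, and it is determined by the first $A$ terms of $\rho_h$. Replace the first row of $B$ by $\rho_hB$, and let $N_h$ be the determinant of the resulting matrix. By linearity in the first row, $N_h$ is $\det B$ times the first entry of $\rho_h$. If $\det B=cQ$, this gives
\[
N_h(\tau_P)=c\,w_P\,h(P)\,Q'(\tau_P).
\]
So $N_1$ is invertible modulo $Q$, and we output $v_k=N_{x_k}/N_1\bmod Q$ for $k\ge2$. The cost is that of one basis computation and $O(n)$ determinants.
\end{proof}

\section{Solving Square Systems}\label{sec:solver}

We now put the three preceding sections together. The algorithm solves the first $n-1$ equations on a random hyperplane, regards that hyperplane as being at infinity, and applies Lemmas~\ref{lem:sums} and~\ref{lem:points}. We allow an inequation $G\ne0$, which lets us discard unwanted components at every level of the recursion.

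\begin{theorem}\label{thm:solver}
Let $F_1,\dots,F_n$ be forms of degree $d$ and let $G$ be a form of degree at most $2d$, all in $\K[X_0,\dots,X_n]$ and given by a circuit of size $L$. Let $\Sigma_k$ be the set of simple zeros of $F_1,\dots,F_k$ at which $G\ne0$. Let $\delta\ge1$ bound $\deg\overline{\Sigma_k}$ for all $k<n$. Then with high probability, a representation of $\Sigma_n$ can be computed with $L(nd)^{O(1)}\delta^{2-1/\omega}$ operations. The algorithm does not need to know $\delta$.
\end{theorem}

\begin{proof}
Choose $n+1$ random linear forms. They are generically independent, and we take them as the new coordinates $X_0,\dots,X_n$. We will compute a normal representation of $\Sigma_n$ in the chart $X_0=1$.

Let $C$ be the union of the components of $\overline{\Sigma_{n-1}}$ on which $F_n$ is not identically zero. Let $Z$ be the set of simple zeros of $F_1,\dots,F_n$ on $C$. A point of $\Sigma_n$ lies on a component of $\overline{\Sigma_{n-1}}$ along which $F_n$ has nonzero differential. Hence $\Sigma_n$ is the set of points of $Z$ where $G\ne0$. Put
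\[
N=d\deg C,\quad a=\lceil N^{1-1/\omega}\rceil,\quad b=\lceil N^{1/\omega}\rceil,\quad A=(d+1)a,\quad M=(d+2)b.
\]
We require three properties of the coordinates.
\begin{enumerate}
\item Every point of $W=C\cap\{X_0=0\}$ is a simple zero of $F_1,\dots,F_{n-1},X_0$ at which $F_nG\ne0$.
\item The function $x_1=X_1/X_0$ is injective on $Z$.
\item If $n\ge2$, the monomials $x_1^ix_2^j$ with $i<A$ and $j<M$ span $\Kb^Z$.
\end{enumerate}
The first holds for generic $X_0$ by Corollary~\ref{cor:hyperplane}, marking the zeros of $F_nG$ on $C$. Given $X_0$, the second holds for generic $X_1$, since each pair of points excludes one hyperplane of choices. Given $X_0$ and $X_1$, the third holds for generic $X_2$ by Lemma~\ref{lem:span}. (If $C$ is empty, all three are vacuous.)

The recursion will restrict the system to $X_0=0$ and use $X_1,\dots,X_n$ as its coordinates. Restriction of linear forms is a surjective linear map, so the corresponding properties are generic at every level. Thus they hold at all levels with high probability, and we assume this from now on.

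If $n=1$, compute $f=F_1(1,T)$ and $g=G(1,T)$. If $f=0$, return the empty set. Otherwise return $Q=f/\gcd(f,(f'g)^d)$, made monic, with $v_1=T$.

If $n\ge2$, recursively solve $F_1,\dots,F_{n-1}$ with the inequation $G\ne0$ on the hyperplane $X_0=0$. The bound $\delta$ remains valid there, because the closure of each restricted set of simple zeros is a union of components of $\overline{\Sigma_k}\cap\{X_0=0\}$. Filter out the points where $F_n=0$. Every remaining point lies on $C$, so by the first property the remaining points are exactly $W$. If $W$ is empty, then so is $C$, and we return the empty set.

Otherwise, the recursive call has given us a normal representation of $W$ in the chart $X_1=1$, and we are in the setting of Section~\ref{sec:sums}. We know $N=d|W|$, and hence $A$ and $M$. Compute the values of $\mu$ by Lemma~\ref{lem:sums}. Recover $Z$ from them by Lemma~\ref{lem:points}, with weights $w_P=J(P)$. Then filter out the points where $G=0$.

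Since $N\le d\delta$ and $b\le a$, Lemma~\ref{lem:sums} costs $L(nd)^{O(1)}Na$ operations and Lemma~\ref{lem:points} costs $(nd)^{O(1)}b^\omega a$. Both $Na$ and $b^\omega a$ are $O(N^{2-1/\omega})$. There are $n$ levels, which gives the claimed bound.

Finally, we make the time bound hold even for unlucky choices. At the end of each level, we check that $Q$ has distinct roots and that the represented points are simple zeros with $G\ne0$. We abort if this check, or any earlier step, fails. Then $|W|\le\delta$ at every level.
\end{proof}

The affine form of the theorem follows at once.

\begin{corollary}\label{cor:affine}
Let $f_1,\dots,f_n,g\in\K[x_1,\dots,x_n]$ have degree at most $d$ and be given by a circuit of size $L$. Let $\delta\ge1$ bound, for every $k<n$, the degree of the closure of the set of simple zeros of $f_1,\dots,f_k$ at which $g\ne0$. With high probability, a representation of the simple zeros of $f_1,\dots,f_n$ at which $g\ne0$ can be computed with $L(nd)^{O(1)}\delta^{2-1/\omega}$ operations.
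\end{corollary}

\begin{proof}
Homogenize the $f_i$ to degree $d$, and let $G$ be $X_0$ times the homogenization of $g$. Apply Theorem~\ref{thm:solver}. Return to the original coordinates and divide by $X_0$, which is invertible modulo $Q$.
\end{proof}

By leaving out the Jacobian in the last step, we can also retain multiple zeros.

\begin{lemma}\label{lem:multiple}
In Theorem~\ref{thm:solver}, suppose that $n\ge2$, that $F_1,\dots,F_n$ have finitely many common zeros in $\PP^n$, and that $\K$ has characteristic zero or greater than $d^n$. Then the set $Z^+$ of all zeros of $F_n$ on the curve $C$ can be computed within the same bound.
\end{lemma}

\begin{proof}
The set $Z^+$ consists of at most $N$ isolated zeros. So the second and third properties above hold generically for $Z^+$ in place of $Z$. The weights $m_P$ lie between $1$ and $d^n$, so they are nonzero in $\K$. At the top level, use $\mu^+$ in place of $\mu$, and omit the final filtering and check.
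\end{proof}

\section{Hilbert's Nullstellensatz}\label{sec:hn}

An arbitrary system can have only singular solutions, and these are invisible to Theorem~\ref{thm:solver}. In this section, we place them on an auxiliary curve. They appear there among the zeros of a form whose other zeros are all simple. We can compute the other zeros, and reciprocity then tells us whether anything is left over.

\subsection{An Auxiliary Curve}

Let $F_1,\dots,F_m\in\K[X_0,\dots,X_n]$ be forms of degree $d$. View $\PP^n$ as the hyperplane $X_{n+1}=0$ in $\PP^{n+1}$, and let $V_0$ be the zero set of the $F_k$ in this hyperplane. For $1\le i\le n+1$, define
\[
G_i=\sum_{k=1}^mc_{ik}F_k+X_{n+1}^{d-1}\,\ell_i,
\]
where the $c_{ik}$ are random scalars and $\ell_i$ is a random linear form in $X_0,\dots,X_{n+1}$. Let $C$ be the closure of the set of common zeros of $G_1,\dots,G_n$ with $X_{n+1}\ne0$. Let $Z^*$ be the set of common zeros of $G_1,\dots,G_{n+1}$ with $X_{n+1}\ne0$.

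\begin{lemma}\label{lem:aux}
With high probability, the following hold.
\begin{enumerate}
\item For each $i\le n+1$, every common zero of $G_1,\dots,G_i$ with $X_{n+1}\ne0$ is simple.
\item The zero set of $G_1,\dots,G_{n+1}$ is $Z^*\cup V_0$.
\item Every isolated point of $V_0$ lies on $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the chart $X_{n+1}=1$, each $G_i$ ranges over a space that contains all polynomials of degree at most one. The first item follows by applying Lemma~\ref{lem:bertini} to $G_1,G_2,\dots$ in turn.

On the hyperplane $X_{n+1}=0$, each $G_i$ is a random combination of the $F_k$. The zero set of $G_1,\dots,G_{i-1}$ in this hyperplane has at most $d^{i-1}$ components. A generic $G_i$ does not vanish identically on any component that is not contained in $V_0$. By induction, the zeros of $G_1,\dots,G_i$ in the hyperplane and outside $V_0$ have dimension at most $n-i$. The case $i=n+1$ is the second item.

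Let $P$ be an isolated point of $V_0$. A component of the zero set of $G_1,\dots,G_n$ in $\PP^{n+1}$ that passes through $P$ has dimension at least one. It is not contained in $V_0$. By the case $i=n$ above, it is not contained in the hyperplane either. So it is a component of $C$.
\end{proof}

When the lemma holds, $C$ is a curve of degree at most $d^n$ or is empty, and $G_{n+1}$ does not vanish identically on any of its components. The divisor of $G_{n+1}$ on $\widetilde C$ is $Z^*+\mathcal D$, where $\mathcal D$ is effective and its support is the set of points above $C\cap V_0$.

\subsection{Deciding Solvability}

We now test whether $\mathcal D$ has a point with $X_0\ne0$. To do so, we evaluate on $\mathcal D$ a rational function that equals $1$ wherever $X_0=0$.

\begin{lemma}\label{lem:test}
Let $f_1,\dots,f_m\in\K[x_1,\dots,x_n]$ have degree at most $d$ and be given by a circuit of size $L$. Let $V\subseteq\Kb^n$ be their zero set. There is a test that uses $L(nd)^{O(1)}d^{(2-1/\omega)n}$ operations and, with high probability, rejects if $V$ is empty and accepts if $V$ has an isolated point.
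\end{lemma}

\begin{proof}
Homogenize the $f_k$ to degree $d$ and carry out the construction above. Then $V$ is the part of $V_0$ where $X_0\ne0$. Choose random linear forms $H_1,H_3$ on $\PP^{n+1}$ and a random scalar $c$, and put $H_2=H_1+cX_0$. Let $W_i=C\cap\{H_i=0\}$.

By Corollary~\ref{cor:hyperplane}, with high probability each $W_i$ consists of simple zeros of $G_1,\dots,G_n,H_i$ at which $X_{n+1}G_{n+1}\ne0$, and $W_3$ is disjoint from $W_1\cup W_2$. Every simple zero of this kind lies on $C$. So Theorem~\ref{thm:solver}, applied on the hyperplane $H_i=0$ with the inequation $X_{n+1}G_{n+1}\ne0$, computes $W_i$. Applied on $\PP^{n+1}$ with the inequation $X_{n+1}\ne0$, it computes $Z^*$. In all four calls we have $\delta\le d^n$.

Consider the rational functions $u=H_1/H_2$ and $v=G_{n+1}/H_3^d$ on $\widetilde C$. Their divisors are $W_1-W_2$ and $Z^*+\mathcal D-dW_3$, which have disjoint supports. Write $u(\mathcal D)$ for the product of the values of $u$ on $\mathcal D$, with multiplicities, and similarly for the other divisors. Weil reciprocity gives
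\[
u(\mathcal D)=\frac{v(W_1)\;u(W_3)^d}{v(W_2)\;u(Z^*)}.
\]
Each product on the right is computed from a representation by a univariate resultant. The test accepts if $u(\mathcal D)\ne1$.

If $V$ is empty, then $X_0=0$ at every point of $\mathcal D$, and so $u(\mathcal D)=1$. Suppose $V$ has an isolated point. By Lemma~\ref{lem:aux}, some point of $\mathcal D$ has $X_0\ne0$. Fix homogeneous coordinates for the points of $\mathcal D$. Taking products with multiplicity,
\[
\prod_{P\in\mathcal D}\big(H_1(P)+cX_0(P)\big)-\prod_{P\in\mathcal D}H_1(P)
\]
is then a nonzero polynomial of degree at most $d^{n+1}$ in $c$ and the coefficients of $H_1$. Hence $u(\mathcal D)\ne1$ with high probability.
\end{proof}

Cutting by random hyperplanes removes the need for an isolated point.

\begin{theorem}\label{thm:hn}
Let $f_1,\dots,f_m\in\K[x_1,\dots,x_n]$ have degree at most $d$ and be given by a circuit of size $L$. With high probability, we can decide whether their zero set $V\subseteq\Kb^n$ is empty, and compute its dimension, with $L(nd)^{O(1)}d^{(2-1/\omega)n}$ operations.
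\end{theorem}

\begin{proof}
Choose random affine-linear polynomials $h_1,\dots,h_n$, and let $V_i=V\cap\{h_1=\dots=h_i=0\}$. Each $V_i$ has degree at most $d^n$. A generic hyperplane contains no component of $V_i$, and its closure contains no component of the part at infinity of the closure of any component of $V_i$. It therefore lowers the dimension by exactly one, where the empty set has dimension $-1$. So with high probability, $V_i$ is finite and nonempty for $i=\dim V$, and is empty for $i>\dim V$.

Run the test of Lemma~\ref{lem:test} on the equations of $V_0',\dots,V_n'$, where $V_0'=V$ and $V_i'=V_i$ for $i\ge1$. Output the largest index that is accepted. If none is accepted, report that $V$ is empty.
\end{proof}

\subsection{Finite Projective Zero Sets}

If $V_0$ is finite, the auxiliary curve lets us find all of it.

\begin{theorem}\label{thm:finite}
Let $\K$ have characteristic zero or greater than $d^{n+1}$. Suppose that forms of degree at most $d$, given by a circuit of size $L$, have finitely many common zeros in $\PP^n$. With high probability, a representation of these zeros can be computed with $L(nd)^{O(1)}d^{(2-1/\omega)n}$ operations.
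\end{theorem}

\begin{proof}
Replace each form $F$ of degree $e<d$ by the forms $X_i^{d-e}F$ for $0\le i\le n$, which does not change the zero set $V_0$. By Lemma~\ref{lem:aux}, the forms $G_1,\dots,G_{n+1}$ have finitely many common zeros, and the zeros of $G_{n+1}$ on $C$ are exactly $Z^*\cup V_0$. Compute this set by Lemma~\ref{lem:multiple}, with the inequation $X_{n+1}\ne0$ defining the curve. Then keep the points where $X_{n+1}=0$.
\end{proof}

\subsection{Bit Complexity}

To handle integer coefficients, we reduce modulo a random prime. We use the following theorem of D'Andrea, Ostafe, Shparlinski and Sombra.

\begin{theorem}[{\cite[Theorem 2.1]{DOSS19}}]\label{thm:doss}
Let $f_1,\dots,f_m\in\mathbb Z[x_1,\dots,x_n]$ have degree at most $d$ and coefficients of absolute value at most $e^h$. Suppose they have a finite number $r\ge0$ of complex zeros. There is a positive integer $\mathfrak A$ with
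\[
\log\mathfrak A\le(11n+4)\,d^{3n+1}h+(55n+99)\log((2n+5)m)\,d^{3n+2}
\]
such that they have exactly $r$ zeros over $\overline{\mathbb F}_p$ for every prime $p\nmid\mathfrak A$.
\end{theorem}

\begin{corollary}\label{cor:bits}
Fix $d\ge2$. Given polynomials of degree at most $d$ in $n$ variables over $\mathbb Z$ or $\mathbb F_q$, we can decide whether they have a common zero over $\mathbb C$ or $\overline{\mathbb F}_q$, respectively, in randomized time $d^{1.5785\,n}$ times a polynomial in the input size. For $d=2$, the first factor is $O(2.99^n)$.
\end{corollary}

\begin{proof}
Take $\omega=2.372$. Then $2-1/\omega<1.5785$ and $2^{1.5785}<2.99$. Over $\mathbb F_q$, apply Theorem~\ref{thm:hn}. Each operation in the extension field takes polynomial time.

Over $\mathbb Z$, it suffices to show that reduction modulo a random prime with polynomially many bits preserves the answer. If the complex zero set is finite, this follows from Theorem~\ref{thm:doss}, as $\mathfrak A$ has at most $\log_2\mathfrak A$ prime factors.

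If the zero set is infinite, it contains an irreducible curve of degree at most $d^n$. Some coordinate $x_i$ is nonconstant on this curve. It omits at most $d^n$ values, since the curve has at most $d^n$ branches at infinity. So for some $c\in\{0,1,\dots,d^n\}$, the system stays solvable after we add the equation $x_i=c$. Repeating this at most $n$ times gives a system with a finite, nonempty zero set. By Theorem~\ref{thm:doss}, that system, and hence the original one, is solvable over $\overline{\mathbb F}_p$ for most primes $p$ with polynomially many bits.
\end{proof}

\section{Conclusions and Open Problems}\label{sec:conclusion}

We have seen that the zeros of a polynomial on a curve can be found from a short expansion of the curve, by way of their power sums. This lowers the exponent of polynomial system solving from $2$ to $2-1/\omega$, over every field and without genericity assumptions.

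We do not know whether the exponent can be brought down to one when the number of unknowns grows. Can $n$ quadratic equations be solved in time $2^{(1+o(1))n}$? The balance in our algorithm between expanding the curve and doing linear algebra gives exponent $3/2$ even if $\omega=2$, so another idea is needed.

Our algorithms detect every solution, but they do not list multiple isolated solutions when the system also has components of positive dimension. The difficulty is that the auxiliary curve may meet such a component in many points that lie on a curve of low degree, and Lemma~\ref{lem:span} does not apply to these points. Can they be filtered out, as the Jacobian filters out the multiple zeros?

Finally, Theorem~\ref{thm:hn} is stated in terms of $d^n$ rather than the geometric degree, and the factor $(nd)^{O(1)}$ in all our bounds has not been optimized. It would be interesting to improve both. It would also be interesting to know how early the method overtakes the Kronecker solver in practice, given that it is subquadratic even without fast matrix multiplication.

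\end{document}
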